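\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rev}{\mathcal{R}}
\newcommand{\defn}[1]{{\bfseries\itshape #1}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\gd}{gd}

\begin{document}
\title{Realization of braids and symmetry classes\\ in the Newtonian three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
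\maketitle

\begin{abstract}
\noindent Three bodies moving periodically in the plane trace out a braid, and the question of which braids can occur goes back to Poincar\'e. For Newtonian gravity and equal masses, Moeckel and Montgomery answered it for motions that are periodic modulo rotations. In this paper we answer it in the inertial frame: every braid on three strings, with any prescribed number of full twists, is realized by infinitely many collision-free periodic solutions. The same holds with any prescribed angle of rotation. We also show that, for each of the symmetry groups $C(3,k/\ell)$ and $D(3,k/\ell)$ of Montaldi and Steckles with $k$ not divisible by 3, every connected component of the space of symmetric loops contains infinitely many Newtonian choreographies with exactly that symmetry. The main new ingredient is a mechanism by which a triangle with positive angular momentum can turn backwards without braiding. The proofs make no use of a computer.
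\end{abstract}

\tableofcontents

\section{Introduction}

In 1896 Poincar\'e \cite{Poincare} looked for solutions of the planar three-body problem in which the mutual distances are periodic and the three sides of the triangle turn through prescribed angles. He proposed to minimize the action. As collisions have finite action for Newton's law, he had to replace that law by a strong force. A century later Moore \cite{Moore} asked the finer question of which braids are realized by periodic solutions. It is the third of Montgomery's four open questions for the $n$-body problem \cite{MontBook}; see also \cite{ACS,MontBraids}.

The figure eight \cite{Moore,CM} drew attention to choreographies, in which the bodies share a single closed curve. Sim\'o \cite{Simo} found several hundred of them numerically for three bodies. Montaldi and Steckles \cite{MS} classified the symmetry groups that a planar choreography can have, and observed that for a strong force each connected component of each symmetry class contains a solution. They pointed out that for Newton's law even the occurrence of the types $D(3,k)$, $k>2$, was a new possibility, and they singled out $D(3,4)$.

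Our aim is to show that, for three equal masses, Newton's law realizes every braid, and every component of every symmetry class in the two infinite families of \cite{MS}.

\subsection{Configurations and symmetries}

We consider three unit masses in $\CC$, moving according to
\begin{equation}\label{eq:newton}
\ddot z_i=\sum_{j\ne i}\frac{z_j-z_i}{|z_j-z_i|^3}
\end{equation}
in the configuration space $X=\{z\in\CC^3\mid \sum z_j=0,\ z_i\neq z_j\text{ for }i\ne j\}$. Thus a \defn{solution} is always free of collisions. The group $\OO(2)\times S_3$ acts on $X$ by isometries of the plane and by relabelling. For $g$ in this group, a \defn{$g$-loop} is a path $\gamma:[0,1]\to X$ with $\gamma(1)=g\cdot\gamma(0)$, and $\Lambda^gX$ is the space of $g$-loops. A solution is said to lie in $\Lambda^gX$ if $z(t+1)=g\cdot z(t)$ for all $t$.

We write $R_\theta$ for the rotation through $\theta$. A \defn{choreography} is a loop of period 1 with $z_{j+1}(t)=z_j(t+\frac13)$. In the notation of \cite{MS}, it is fixed by the group $C(3,k/\ell)$, where $k$ and $\ell$ are coprime, if
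$$z_j(t+1/k)=\ee^{2\pi\ii\ell/k}z_j(t).$$
It is fixed by $D(3,k/\ell)$ if in addition $z_1(-t)=\overline{z_1(t)}$. These groups have orders $3k$ and $6k$. By \cite{MS}, they and three exceptional groups are, up to conjugacy, the finite symmetry groups of three-body choreographies of least period 1.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $g\in\SO(2)\times S_3$. Every connected component of $\Lambda^gX$ contains infinitely many solutions of \eqref{eq:newton}, no two of which are related by a symmetry of the equations.
\end{theorem}

Taking $g$ to be the identity, a permutation or a rotation gives the following.

\begin{corollary}\label{cor:braids}
\begin{enumerate}
\item Every free homotopy class of loops in $X$, that is, every conjugacy class of the pure braid group $P_3$, contains infinitely many periodic solutions. This includes the trivial class.
\item Every conjugacy class of the braid group $B_3$ is realized by infinitely many periodic motions of three unlabelled bodies.
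\item Poincar\'e's problem is always solvable: for any real $\theta$ and integers $k,l$ there is a solution with periodic mutual distances whose sides turn through $\theta$, $\theta+2\pi k$ and $\theta+2\pi l$ in one period.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:choreo}
Let $G=C(3,k/\ell)$ or $D(3,k/\ell)$, with $k$ not divisible by $3$. Every connected component of the space of loops in $X$ fixed by $G$ contains infinitely many geometrically distinct solutions of \eqref{eq:newton} whose symmetry group is exactly $G$.
\end{theorem}

The condition on $k$ is sharp: if $3$ divides $k$ then the triangle is always equilateral, and the only solutions are the circular ones \cite{MS}. Parts (1) and (3) of the corollary also hold for all masses in a fixed neighbourhood of equal masses (Remark~\ref{rmk:masses}).

\paragraph{Comparison to earlier work}
The closest result is that of Moeckel and Montgomery \cite{MM}, which rests on Moeckel's symbolic dynamics near triple collision \cite{Moe81,Moe89}. They realize every free homotopy class of $X/\SO(2)$ by a solution which is periodic in some rotating frame. Passing to this quotient loses the centre of the braid group, and the angle of rotation is not controlled. So their theorem does not produce periodic solutions in the inertial frame, nor choreographies. Variational methods do produce these, but only in special classes, such as the eight \cite{CM}, Chen's retrograde orbits \cite{Chen} and Yu's chains \cite{Yu}.

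We take from \cite{Moe89,MM} the plan of the construction. Orbits which begin and end in triple collision are produced by the spiralling at the Euler rest points, and are joined together by a small angular momentum. We prove the version we need in Sections~\ref{sec:passage} and \ref{sec:gluing}.

The difficulty with this plan is that every joint spins the triangle once, always in the direction of the angular momentum. By itself it therefore yields only braids with very many full twists. There are two new steps. First we find a collinear orbit (Proposition~\ref{prop:exchange}) with whose help one can form a chain of 40 pieces that is trivial modulo rotations and turns the triangle \emph{backwards} twice (Proposition~\ref{prop:negative}). Secondly we show that each joint turns the triangle by strictly more than $2\pi$ (Lemma~\ref{lem:twist}), which allows the total angle to be adjusted exactly.

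\begin{remark}
Our solutions pass many times near triple collision. Thus Theorem~\ref{thm:choreo} gives Newtonian choreographies with the symmetry of the `Celtic knot' of \cite{MS}, and in the same connected component, but it does not show that the action minimizer pictured there is free of collisions. The three exceptional groups force the angular momentum to vanish, and are not covered.
\end{remark}

\paragraph{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:collinear} constructs the collinear orbits we need, and Section~\ref{sec:passage} describes the motion near triple collision. These are glued together in Section~\ref{sec:gluing}, and the theorems are proved in Section~\ref{sec:proofs}.

\section{Shapes, words and twists}\label{sec:prelim}

\subsection{Notation}

Put $r^2=\sum|z_j|^2$. The \defn{shape} $s$ of a configuration is its class in $\CC P^1$, which in the quotient metric is a sphere of radius $\frac12$. The poles $L_\pm$ are the equilateral shapes. The equator consists of the collinear shapes, or syzygies. It is cut by the binary collisions into three arcs, labelled $\mathsf1,\mathsf2,\mathsf3$ according to the body in the middle, and the Euler shape $E_j$ is the midpoint of arc $j$. Regarding $s$ and the three collision points $b_k$ as unit vectors, the force function is $U(s)/r$, where
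$$U(s)=\sum_k(1-\langle s,b_k\rangle)^{-1/2}.$$

The sequence of syzygies of a path between equilateral configurations defines its \defn{word}, an element of the group $\langle\mathsf1,\mathsf2,\mathsf3\mid\mathsf1^2,\mathsf2^2,\mathsf3^2\rangle$. Words are odd or even according to their length. The word and the initial pole determine the homotopy class of the path of shapes. The \defn{twist} of any path in $X$ is
$$\tw=\frac1{6\pi}\sum_{i<j}\int d\arg(z_i-z_j).$$
A full rotation has twist 1, and an isosceles motion with fixed axis has twist 0. As $X$ is a principal $\CC^*$-bundle over the space of shapes, the initial point, word and twist determine a path up to homotopy and a rescaling of its end point.

\begin{lemma}\label{lem:components}
Let $g=(R_\theta,\pi)$ and let $\mathcal C$ be a component of $\Lambda^gX$. There are a word $\mathsf w$ and a number $T_*$ with the following property. Suppose that $\gamma$ has twist $T_*$, that $\gamma(1)=R_{\theta'}\pi\gamma(0)$ for some $\theta'$, and that the shape of $\gamma$ can be deformed through $\pi$-loops to a path from $L_+$ with word $\mathsf w$. Then $\gamma\in\mathcal C$.
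\end{lemma}

\begin{proof}
Choose $\gamma_0\in\mathcal C$ starting over $L_+$, and let $\mathsf w,T_*$ be its word and twist. Lift the deformation to one of $\gamma$ through $(R_{\theta'},\pi)$-loops, ending with a path that starts at $\gamma_0(0)$. The twist of such loops is determined modulo $\frac13$, so it stays constant. The final path has the same word and twist as $\gamma_0$. Hence $R_{\theta'}=R_\theta$ and the two are homotopic.
\end{proof}

For $\mathsf w=i_1\cdots i_m$ and $j\in\{1,2,3\}$ put
\begin{equation}\label{eq:tj}
\mathrm t_j(\mathsf w)=\frac13\sum_{k=1}^m(-1)^{k-1}[i_k-j],
\end{equation}
where $[\,\cdot\,]\in\{-1,0,1\}$ is the residue modulo 3. This is well defined on the group, and $\mathrm t_j(\mathsf{ww}')=\mathrm t_j(\mathsf w)\pm\mathrm t_j(\mathsf w')$ according as $\mathsf w$ is even or odd.

The formula has the following meaning. Take a motion on a fixed line with body $j$ in the middle, and replace each binary collision by a small loop of the two bodies around each other. Join its ends to the poles along the meridian of $E_j$. Each loop contributes $\pm\frac13$ to the twist and one letter other than $j$ to the word. The sign is reversed by reflection and is unchanged by relabelling, and odd permutations exchange the hemispheres. So, with the poles suitably named, \emph{such a path from $L_\pm$ with word $\mathsf w$ has twist $\pm\mathrm t_j(\mathsf w)$.}

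\subsection{Equations of motion}

We work at energy $-1$, and rescale the period at the end. Let $c$ be the angular momentum. In McGehee's variables \cite{McGehee,Moe89}, with $d\tau=r^{-3/2}dt$ and $\omega=c/\sqrt r$, the reduced equations are
\begin{equation}\label{eq:mcgehee}
\begin{gathered}
r'=vr,\qquad \omega'=-\tfrac12v\omega,\qquad v'=\tfrac12|s'|^2+\tfrac12\omega^2-r,\\
\nabla_\tau s'+\tfrac12vs'+2\omega Js'=\nabla U,\qquad v^2+\omega^2+|s'|^2=2U-2r.
\end{gathered}
\end{equation}
Here $J$ is the complex structure. The angle $\theta$ of the configuration, measured from a local section of the bundle, satisfies $\theta'=\omega-\mathsf a(s')$, where $d\mathsf a$ is twice the area form. The invariant set $r=0$ describes the motions of zero energy up to similarity.

Let $\Rev$ denote time reversal composed with complex conjugation. It preserves $c$ and exchanges the poles.

On $r=\omega=0$ there are rest points over the poles with $v=\pm\sqrt6$. There are also rest points $E_j^\pm$ over $E_j$ with $v=\pm v_E$, where $v_E^2=5\sqrt2$, so that $v_E=2.6591\ldots$

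Near the meridian of $E_j$ we use coordinates $(\ell,n)$, where $\ell$ is arclength along the meridian and $n$ is the signed distance from it. The metric is $\cos^22n\,d\ell^2+dn^2$.

\begin{lemma}\label{lem:connection}
From the rest point with $v=\sqrt6$ over either pole there is an orbit to $E_j^+$ in $r=\omega=n=0$. Along it $6<v^2<v_E^2$ and, with $u=\ell'$,
$$Q:=U_{nn}-4u^2\geq\tfrac15,\qquad U_{nn}-U_{\ell\ell}\leq\tfrac{15}2U-1.$$
\end{lemma}

We call this orbit the \defn{connection}. Its existence is well known \cite{Moe81}. Variations normal to the isosceles problem satisfy $n''+\frac12vn'=Qn$.

\begin{proof}
Follow the unstable branch that sets out towards $E_j$. Since $v$ increases and $v^2\le2U$, it cannot return to a pole, and so it tends to $E_j^+$.

The Hessian of $U$ in a unit direction $e$ is $\sum(3f_k^5\langle e,b_k\rangle^2-2\langle s,b_k\rangle f_k^3)$, where $f_k=(1-\langle s,b_k\rangle)^{-1/2}$. On the meridian two of the $f_k$ have a common value $f\in[1,\sqrt2]$, and we obtain
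$$U_{nn}\geq\tfrac92f^5-4f^3+4f\geq\tfrac92,\qquad U_{nn}-U_{\ell\ell}\leq\tfrac92f^5\le18f,\qquad U\geq2f+2^{-1/2}.$$
Together with $u^2\leq5\sqrt2-6$, these give both inequalities.
\end{proof}

The same formula gives $U_{\ell\ell}=-7/\sqrt2$ and $U_{nn}=29/\sqrt2$ at $E_j$.

\section{Collinear ejection--collision orbits}\label{sec:collinear}

In this section $c=0$ and body 2 is in the middle. A collision of bodies 1 and 2 is of \defn{type} 1, and a collision of bodies 2 and 3 is of type 3. The type is the letter that a nearby planar orbit acquires. For the general theory of the collinear problem see \cite{McGehee,Kaplan}.

\subsection{Regularization}

Write $a,b,d$ for the distances $r_{12},r_{23},r_{13}$, and define elliptic coordinates by $\cosh\xi=(a+b)/d$ and $\cos\eta=(a-b)/d$. The metric on shapes is $h\,(d\xi^2+d\eta^2)$, where
$$h=\frac{3(\cosh^2\xi-\cos^2\eta)}{(2+\cosh^2\xi+\cos^2\eta)^2},\qquad F_0:=2hU=\frac{\sqrt6\,(\cosh^2\xi+4\cosh\xi-\cos^2\eta)}{(2+\cosh^2\xi+\cos^2\eta)^{3/2}}.$$
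Put $W=v^2+2r$ and $F=F_0-Wh$. In the time $d\vartheta=d\tau/h$ the equations become
\begin{equation}\label{eq:reg}
\dot\xi^2+\dot\eta^2=F,\qquad\dot r=vrh,\qquad\dot v=\tfrac12F-rh,\qquad\dot W=vF,\qquad \ddot\xi+\tfrac12vh\dot\xi=\tfrac12F_\xi,
\end{equation}
with a similar equation for $\eta$. Both types of collision are now regular, and they remain so for $c\neq0$.

The collinear problem is $\xi=0$. Its collisions are at $\eta\in\pi\mathbb Z$, with $\eta=0$ of type 3. With $p=\sin^2\eta$ and $m=1-p$ we have there $h=3p(4-p)^{-2}$ and $F_0=\sqrt6(4+p)(4-p)^{-3/2}$. A \defn{normal field} along a collinear orbit is a solution of the linearized equation
\begin{equation}\label{eq:normal}
\ddot\xi+\tfrac12vh\dot\xi+q\xi=0,\qquad q=\frac{3(4-3p)}{(4-p)^3}\Bigl(W-\sqrt{\tfrac32(4-p)}\Bigr)\leq\tfrac3{16}(W-2.12)_+.
\end{equation}

We shall use the following elementary facts on $\xi=0$:
\begin{gather}
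\sqrt{3/2}+3.39\,h\leq F_0\leq1.56+2.4\,h,\label{eq:F1}\\
1.22\,m\leq(1-p/4)^2(F_0-v_E^2h)\leq1.282\,m,\label{eq:F2}\\
\int_0^\pi F_0\,d\eta<1.74\,\pi,\qquad\int_0^{\pi/2}h\,d\eta=\frac{\pi}{8\sqrt3}.\label{eq:F3}
\end{gather}
To check them put $x=p/4$. Then $(1-x)^2h=\frac34x$, and $(1-x)^2F_0=\sqrt{3/2}\,(1+x)\sqrt{1-x}$ is increasing and concave on $[0,\frac14]$. So it suffices to verify \eqref{eq:F1} at the end points, while \eqref{eq:F2} compares a concave function with its chord and with its tangent at $x=\frac14$. Finally $F_0$ has positive Taylor coefficients in $p$. Bounding the tail by means of its value at $p=1$ gives $F_0\leq1.225+0.766p+0.259p^2+0.109p^3$, which implies the inequality in \eqref{eq:F3}.

\subsection{The collision manifold}

On $r=0$ the points $E^\pm=E_2^\pm$ are saddles, and $dv/|d\eta|=\frac12\sqrt{F_0-v^2h}$. The direction of motion cannot change while $|v|<v_E$.

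\begin{lemma}\label{lem:manifold}
On $r=0$, a collision of type $3$ with $v=0$ is followed by collisions of types $1,3,3,3,\dots$ Each unstable branch of $E^-$ has infinitely many collisions, the first two being of different types.
\end{lemma}

\begin{proof}
Let $v_*$ be the value of $v$ at the last collision on a stable branch of $E^+$. A collision with $-v_*\le v<v_*$ is followed by one of the other type. A collision with $v>v_*$ is followed by infinitely many of the same type.

We first show that $1.987<v_*<2.11$. After that last collision, regard $\Delta=v_E-v$ as a function of $y=|\sin\eta|$. The lower bound in \eqref{eq:F2} gives $\Delta(0)>0.55$. The upper bound, together with $\frac38v_E<1$, gives
\begin{equation}\label{eq:Delta}
\bigl(2(1-p/4)\Delta_y\bigr)^2\leq1.282+p\Delta/m.
\end{equation}
Let $\bar\Delta=0.568(1-y)+0.104(1-y^3)$. Then $\bar\Delta/m=0.104y+0.672/(1+y)\leq0.44+0.232m$, while
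$$\bigl(2(1-p/4)\bar\Delta_y\bigr)^2=(1.136+0.184p+0.156pm)^2\geq1.29+p(0.45+0.32m).$$
So $\bar\Delta$ satisfies the reverse of \eqref{eq:Delta}, strictly. The number $\Theta=\sup\Delta/\bar\Delta$ is finite, since $\Delta=O(m)$ on the stable branch. If $\Theta\geq1$, then $\sup|\Delta_y/\bar\Delta_y|<\sqrt\Theta$, and integrating from $y=1$ gives $\Theta<\sqrt\Theta$, which is absurd. Hence $\Delta(0)<0.672$, and the bounds on $v_*$ follow.

Now take the orbit with $v=0$ at $\eta=0$, and let $v_1=v(\pi)$. For $\eta\le\pi/2$ its slope at $\pi-\eta$ is at most its slope at $\eta$, so $v(\eta)+v(\pi-\eta)\geq v_1$. By the Cauchy--Schwarz inequality and \eqref{eq:F3},
$$v_1^2\leq\frac\pi4\int_0^\pi(F_0-v^2h)\,d\eta\leq\frac\pi4\Bigl(1.74\,\pi-\frac{\pi v_1^2}{16\sqrt3}\Bigr).$$
Hence $v_1<1.986<v_*$.

While $|v|\leq2.11$, \eqref{eq:F1} gives $F>0.87$, so $v$ gains more than $1.46$ between collisions of different types. Thus $v(2\pi)>v_*$, which proves the first assertion.

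An unstable branch of $E^-$ has its first collision at $v=-v_*<-v_1$. Compare it with the orbit just considered, which has consecutive collisions at $v=-v_1,0,v_1$. The first three collisions of the branch then have $v<v_*$, and by the bound on the gain the fourth has $v>v_*$.
\end{proof}

\subsection{Symmetric arcs}

A collinear orbit with $r>0$ either tends to $E^-$, which is a triple collision, or exists for all positive time \cite{McGehee}. In the second case it has infinitely many binary collisions. Otherwise the velocities of the outer bodies would converge, so $a^{-2}+b^{-2}$ would be integrable, whereas the energy forces $\min(a,b)\leq\frac52$.

An orbit that passes close to $E^-$ and is not on its local stable manifold follows one of the two unstable branches. Which one is decided by the sign of an analytic function defining that manifold.

\begin{lemma}\label{lem:isolated}
Every orbit from $E^+$ to $E^-$ is isolated among those with the same number of binary collisions.
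\end{lemma}

\begin{proof}
The orbits leaving $E^+$ with $r>0$ form an interval. If the lemma failed, then by Lemma~\ref{lem:manifold} and analyticity some open subinterval would consist of orbits tending to $E^-$ after exactly $k$ collisions. Take a maximal one.

It cannot reach an end of the whole interval, because orbits there follow an unstable branch of $E^+$ in $r=0$, which has infinitely many collisions. So it has an end point. The corresponding orbit has at most $k$ binary collisions, and hence tends to $E^-$. By Lemma~\ref{lem:manifold}, the nearby orbits of the subinterval are then on the local stable manifold. By analyticity so are all nearby orbits, contradicting maximality.
\end{proof}

A collinear state is \defn{symmetric} if it is fixed by $\Rev$. It is then either a state of rest or a binary collision with $v=0$. The symmetric states form analytic curves.

\begin{definition}
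An \defn{arc} is an orbit from $E^+$ to $E^-$ through a symmetric state, its \defn{midpoint}, at which the curve of symmetric states passes from one side of the stable manifold of $E^-$ to the other. Its \defn{symmetric field} is the normal field fixed by $\Rev$, which is unique up to a factor. At the midpoint this field has $\dot\xi=0$ in the case of a collision, and $\xi=0$ in the case of rest.
\end{definition}

\begin{lemma}\label{lem:shoot}
Let $I$ be an interval of symmetric states whose next $k\geq0$ collisions have the same types, and suppose that both types occur as collision number $k+1$. Then $I$ contains the midpoint of an arc with just those $k$ collisions after the midpoint. Moreover, near an end point in $I$ of a maximal subinterval on which collision $k+1$ has a given type, collision $k+2$ has the other type.
\end{lemma}

\begin{proof}
The states in $I$ with no collision number $k+1$ are locally the zeros of the analytic function mentioned above. They are isolated by Lemma~\ref{lem:isolated}, and at one of them the sign must change. The last statement follows from Lemma~\ref{lem:manifold}.
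\end{proof}

\subsection{Binary arcs}

\begin{proposition}\label{prop:binary}
For every $K\geq0$ there is an arc with exactly $K$ collisions, all of type $3$. Its symmetric field is non-zero at each collision, and changes sign an odd number of times between consecutive collisions.
\end{proposition}

We call these arcs, and their images under relabelling, \defn{binary arcs}.

\begin{proof}
Consider the curve of states of rest, and the curve of symmetric collisions of type 3. At one end of each, body 1 is very far away, so that arbitrarily many collisions of type 3 follow. Each curve also contains a state followed by a collision of type 1, by symmetry in the first case and by Lemma~\ref{lem:manifold} in the second. Applying Lemma~\ref{lem:shoot} repeatedly at the far end gives arcs with $K=2k$ and $K=2k+1$ for every $k$.

The assertion about the field is trivial for $K\leq1$. For $K\geq2$ we use physical time, running from the midpoint to the triple collision. Let $x=b$ and $y=a+x/2$ be the Jacobi distances. Then
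$$\ddot x=-2x^{-2}+P,\qquad P=a^{-2}-d^{-2}>0,\qquad \ddot y=-\tfrac32(a^{-2}+d^{-2})\leq-3y^{-2}.$$
Thus $y$ decreases. Since $\ddot a-\ddot x=3x^{-2}-3a^{-2}$, the function $a-x$ has no negative minimum. So $x\leq a$, and $x$ is concave between collisions.

Let $x_0$ be the maximum of $x$ after the last binary collision. The quantity $\frac12\dot x^2-2/x$ has differential $P\,dx$, and $P$ decreases as $y$ increases. Comparing the two sides of each collision, we see that the earlier maxima of $x$ are smaller. Hence $x\leq x_0$ and $\dot x^2\leq4/x-4/x_0$ throughout, and in particular $x^2\dot x^2\leq x_0$.

The time from the last binary collision to the triple collision is therefore at least $\frac\pi2x_0^{3/2}$. It is also at most $\frac\pi2(y_0^3/6)^{1/2}$, where $y_0$ is the value of $y$ at that binary collision. So $y\geq6^{1/3}x_0>1.8\,x_0$ up to the last binary collision.

For a normal field, let $G$ be the angular momentum of the pair and $\psi$ the angle between the Jacobi vectors. Then
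$$\dot G=k\psi,\qquad\dot\psi=-G\Bigl(\frac2{x^2}+\frac3{2y^2}\Bigr),\qquad k=\tfrac12xy(a^{-3}-d^{-3}).$$
Both $G$ and $\chi=G\dot x-\psi$ are continuous through collisions, since $\chi$ measures the direction of the Laplace vector of the pair. The symmetric field has $\chi=0$ and $G\ne0$ at the midpoint. The ratio $\mu=\chi/G$ satisfies
$$\dot\mu=P+\frac3{2y^2}+k(\dot x-\mu)^2.$$
Up to the last binary collision we have $e:=x/2y<0.28$, and so
$$\frac P{|\ddot y|}=\frac{4e}{3(1+e^2)}<0.38,\qquad\frac k{|\ddot y|}=\frac{x^2(3+e^2)}{6y(1-e^4)}\le0.52\,\frac{x^2}y,\qquad k=\frac{x^2(3+e^2)}{2y^3(1-e^2)^3}\leq\frac{2x^2}{y^3}.$$
Consequently $0\leq\dot\mu\leq\frac32|\ddot y|+2k\mu^2$. As $M=\frac32|\dot y|$ is increasing, it follows that
$$\frac\mu M\leq1+\int2kM\Bigl(\frac\mu M\Bigr)^2dt,\qquad\text{where}\qquad\int2kM\,dt\leq\int_{1.8x_0}^\infty\frac{6x_0^2}{y^3}\,dy<1.$$
Therefore $\mu$ stays finite, and $G$ has the same sign at all the collisions. At a collision $G$ is a non-zero multiple of $\xi$. Moreover $\psi$ has the sign of $G$ just after a collision and the opposite sign just before the next. This completes the proof.
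\end{proof}

\subsection{The exchange arc}

\begin{proposition}\label{prop:exchange}
There is an arc whose collisions have types $3,\dots,3,1,3,1,3,\dots,3$, and whose symmetric field has no zero on the closed interval between the two collisions of type $1$.
\end{proposition}

We fix one such arc and call it the \defn{exchange arc}.

\begin{proof}
Parametrize the symmetric collisions at $\eta=0$ by their size $r_0\geq0$. Let $I_k=[0,r_k)$ be the maximal interval on which the next $k$ collisions are the first $k$ terms of $1,3,3,\dots$ It is non-empty by Lemma~\ref{lem:manifold}, and it is bounded. By Lemma~\ref{lem:shoot}, for $k\geq2$ we have $r_{k+1}<r_k$, and $I_k$ contains the midpoint of an arc with collisions of the stated form. The intersection $I_\infty$ of the $I_k$ is a compact interval. By continuity it suffices to show that, for $r_0\in I_\infty$, the symmetric field has no zero in $0\leq\eta\leq\pi$.

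\emph{Step 1: $r$ is non-decreasing and $r\leq1.65$ for $0\leq\eta\leq3\pi/2$.} Let $r_0>0$. After $\eta=\pi$, body 1 never collides again. Since $\ddot y\leq-3/y^2$, this requires $\dot y^2\geq6/y$. At $\eta=3\pi/2$ we have $a=b$, $y=\frac32a$ and $r=\sqrt2a$. The energy then gives $-1\geq\frac13\dot y^2-\frac5{2a}\geq-\frac7{6a}$, so $r<1.65$ there. By \eqref{eq:reg},
\begin{equation}\label{eq:LJ}
\frac{d(\sqrt r\,v)}{d\eta}=\frac{\sqrt r\,(F_0-4rh)}{2\sqrt F},\qquad\frac{d(2\sqrt r)}{d\eta}=\frac{\sqrt r\,v\,h}{\sqrt F}.
\end{equation}
Thus $r$ increases as long as $r<v_E^2/4=1.76\ldots$ The set of $r_0\in I_\infty$ for which $r\leq1.65$ on $[0,3\pi/2]$ is therefore both open and closed, and it contains $0$.

\emph{Step 2: $r_0<1.2$.} Otherwise $W\geq2.4$, and \eqref{eq:F1} gives $F\leq1.56$ and $F_0-4rh\geq1.22-1.07\sin^2\eta$, where we have used $h\le\frac13\sin^2\eta$. By \eqref{eq:LJ},
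$$\sqrt r\,v\geq0.438\,(0.685\,\eta+0.2675\sin2\eta).$$
Over $[0,3\pi/2]$ we have $\int h\sin2\eta\geq0$ and $\int\eta h\geq\frac{9\pi}4\cdot\frac\pi{8\sqrt3}>1.6$. So $2\sqrt r$ increases by more than $0.8\times0.3\times1.6=0.384$. This contradicts $2(\sqrt{1.65}-\sqrt{1.2})<0.379$.

\emph{Step 3.} Put $W_0=2r_0<2.4$. On $[0,\pi]$ we have $F\leq1.56+\frac13(2.4-W_0)$ and $v\leq\frac12\int\sqrt F\,d\eta$. Therefore
$$W\leq W_0+\Bigl(\tfrac12\int_0^\eta\sqrt F\,d\eta\Bigr)^2\leq2.4+0.39\,\eta^2.$$
Since $(\eta^2-\pi^2/4)\sin^2\eta\leq3\pi/4$, it follows from \eqref{eq:F1} that $F>0.9$. Let $\vartheta_1$ be the time at which $\eta=\pi$. By \eqref{eq:normal},
$$\int_0^{\vartheta_1}(\vartheta_1-\vartheta)\,q_+\,d\vartheta\leq\frac3{16\times0.9}\int_0^\pi(\pi-\eta)(0.28+0.39\,\eta^2)\,d\eta<0.95.$$
Suppose that the solution with $\xi(0)=1$ and $\dot\xi(0)=0$ had a first zero in $(0,\vartheta_1]$. Integrate \eqref{eq:normal} twice, starting from the maximum of $\xi$ before that zero. As $vh\geq0$, we find that the integral above is at least 1, a contradiction.
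\end{proof}

\section{Passage near triple collision}\label{sec:passage}

For $\omega>0$ put $V=(v^2+\omega^2)^{1/2}$, and define $\sigma$ by $\sinh\sigma=v/\omega$. Then
$$v=V\tanh\sigma,\qquad\omega=V\sech\sigma,\qquad rV^2=c^2\cosh^2\sigma,\qquad\sigma'=(U-2r)/V.$$
While $r$ is small we use $\sigma$ as time, and a dot now means $d/d\sigma$. Introduce two small parameters $\kappa,\eps$ and put
$$c=\eps\kappa,\qquad\kappa=2\ee^{-\Sigma},\qquad t=\sigma-\Sigma,\qquad\hat\omega=\kappa\ee^{-t},\qquad\hat r=\eps^2\ee^{2t}.$$
Near the connections, \eqref{eq:mcgehee} becomes an analytic system $\dot y=f(y,\hat\omega,\hat r)$ for $y=(s,s')$. The case $\eps=0$ is the flow on $r=0$, and the case $\kappa=0$ is the flow on $\omega=0$.

\subsection{Near the Lagrange shape}

Let $s\in\CC$ be a normal coordinate at a pole, so that $U=3+\frac94|s|^2+\cdots$.

\begin{lemma}\label{lem:lagrange}
There is a constant $C$ such that the following holds for all small $\delta>0$, $\kappa>0$ and $\eps\geq0$. Given $x^\pm$ with $|x^\pm|\leq\delta$, there is a unique orbit on $-\Sigma\leq\sigma\leq\Sigma$ with
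$$s(\pm\Sigma)=x^\pm,\qquad|s|+|\dot s|\leq C\delta\,\ee^{-6(\Sigma-|\sigma|)/5}.$$
It depends continuously on the data. If $\eps=0$ and $\kappa\to0$, it converges on bounded intervals of $t$, uniformly in $x^\pm$, to the orbit in the local unstable manifold of the Lagrange rest point with $s=x^+$ at $t=0$.
\end{lemma}

We call this orbit a \defn{passage}.

\begin{proof}
The equation is $\ddot s+(\tanh\sigma+4\ii\sech\sigma)\dot s-3s=N$. Here $N$ vanishes at $s=\dot s=0$, and its derivative in $(s,\dot s)$ is $O(|s|+|\dot s|+\eps^2)$. Put $s=\ee^{-2\ii\gd\sigma}\psi$, where $\gd\sigma=\arctan\sinh\sigma$. The linear part becomes the real operator
$$\mathcal L\psi=-\ddot\psi-\tanh\sigma\,\dot\psi+(3-4\sech^2\sigma)\psi.$$
We have $\mathcal L\cosh^a=(3-a-a^2)\cosh^a+(a^2-4)\cosh^{a-2}$. Hence
$$\Phi=\cosh^{6/5}+\cosh^{-4/5}+4\cosh^{-2}\qquad\text{satisfies}\qquad\mathcal L\Phi\geq0.06\,\Phi.$$
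By the maximum principle, the Dirichlet problem for $\mathcal L$ has an inverse which is bounded, uniformly in $\Sigma$, for the norm $\sup(|\psi|+|\dot\psi|)/\Phi$. The contraction principle gives existence and uniqueness. Continuity and convergence follow from uniqueness and the uniform bound.
\end{proof}

\subsection{Near the Euler shape}\label{sec:euler}

At $E_j^+$ the linearized equation is $\ddot x+\dot x=\frac{58}5x$ along the equator, and $\ddot x+\dot x=-\frac{14}5x$ along the meridian. We take corresponding linear coordinates $y=(\alpha,\alpha_s,\zeta)$. Here $\alpha$ is unstable, $\alpha_s$ is stable, and $\zeta\in\CC$ has eigenvalue
$$\lambda=-\tfrac12+\ii\beta,\qquad\beta^2=51/20.$$
The collinear problem is $\zeta=\hat\omega=0$. From now on we only use $\eps=0$ and those $\eps>0$ for which $\eps^{\ii\beta}=1$.

Let $x(\rho)$ be the shape of the connection at time $t=\rho$, with $\rho$ so negative that $|x(\rho)|<\delta$. Fix a large $t_1$ and a small $\hat r_0$, and define $t_2$ by $\hat r(t_2)=\hat r_0$. A \defn{branch} with data $(x^-,x^+,\alpha)$, where $x^+$ is near $x(\rho)$, consists of two pieces:
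\begin{itemize}
\item the passage from $x^-$ to $x^+$, continued up to $t=t_1$;
\item the orbit near $E_j^+$ on $[t_1,t_2]$ which has the same values of $\alpha_s,\zeta$ at $t_1$, and has the given value of $\alpha$ at $t_2$.
\end{itemize}
Let $\mathsf m$ be the jump in the unstable coordinate at $t_1$. The branch is an orbit precisely when $\mathsf m=0$.

The second piece is the solution of Shilnikov's boundary value problem at a hyperbolic rest point \cite{Shilnikov,Deng}. For small boundary data this solution exists, is unique and continuous in the data, and satisfies $|y|\leq C(\ee^{-\nu(t-t_1)}+\ee^{-\nu(t_2-t)})$ for some $\nu>0$. As $\eps\to0$, its initial part converges to an orbit of the stable manifold. Its final part converges to the collinear ejection orbit with coordinate $\alpha$ at $\hat r=\hat r_0$. This defines branches for $\eps=0$.

\begin{lemma}\label{lem:euler}
For $\eps=0$ the limit $z=\lim_{t\to\infty}\ee^{-\lambda t}\zeta$ exists, and it is continuous in $x^\pm$ and $\kappa\geq0$. As $\eps\to0$, the function $\zeta/\sqrt\eps$ converges on the final part of the branch to the normal field asymptotic to $z\,\hat r^{\lambda/2}$. For $\eps=\kappa=0$ and $x^+=x(\rho)$ we have
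$$\mathsf m=0,\qquad\partial\mathsf m/\partial n\neq0,\qquad z=z_0\ee^{\lambda\rho}\quad\text{with }z_0\neq0.$$
\end{lemma}

\begin{proof}
Since the collinear problem is invariant, $\dot\zeta=\lambda\zeta+O((|y|+\hat r)|\zeta|)+O(\hat\omega)$. By Gronwall's inequality $\ee^{-\lambda t}\zeta$ is bounded, and its variation on $[t_1+T,t_2-T]$ tends to zero as $T\to\infty$, uniformly in the data. As $\ee^{\lambda t}=\sqrt\eps\,\hat r^{\lambda/2}$, the first two statements follow.

When $\kappa=0$ the same inequality bounds $|\ee^{-\lambda t}\zeta|$ from below, so $z_0\neq0$. Finally, a variation of $x^+$ in the direction of $n$ has $nn'>0$. Since $Q>0$ it does not decay, and so it is not tangent to the stable manifold of $E_j^+$.
\end{proof}

\subsection{Dependence on the past}

The symmetric field of the exchange arc might vanish at one of the outer collisions. The next lemma will let us avoid using exactly that field.

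\begin{lemma}\label{lem:past}
The number $\delta$ can be chosen so that the following holds. Take two disjoint compact segments in the $\delta$-disc, both on the meridian towards some $E_i$. They have convex neighbourhoods $N_1,N_2$ such that, for $\eps=0$ and all small $\kappa>0$, two branches with $\mathsf m=0$, with $x^+$ near $x(\rho)$, and with $x^-$ in $N_1$ and $N_2$ respectively, have different values of $z$.
\end{lemma}

\begin{proof}
Each of the three meridians makes an angle of at least $\pi/6$ with the normal to the meridian of $E_j$. Choose $N_1,N_2$ so thin that all differences $x_1^--x_2^-$ make an angle of at least $\pi/12$ with that normal.

Suppose that $z_1=z_2$ along a sequence $\kappa\to0$. After passing to a subsequence, Lemma~\ref{lem:euler} shows that both orbits converge to the same time translate of the connection. Normalize their difference $\Delta y$ to have size 1 at $t=0$. For $t\geq t_1$ it is a bounded solution of a linear system whose coefficients converge exponentially to those at $E_j^+$. Hence $|\Delta y|\leq C\ee^{-t/2}$, and $\ee^{-\lambda t}\Delta\zeta$ tends to $0$ as $t\to\infty$, uniformly in $\kappa$.

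A limit of $\Delta y$ is therefore a decaying variation of the connection whose isosceles component vanishes. That is, it is the decaying solution of $n''+\frac12vn'=Qn$. It has $\dot n/n<0$, and so as $\delta\to0$ the value of $\dot n/n$ at $t=0$ tends to $-\frac12(1+\sqrt{13})$, the negative exponent at the Lagrange rest point.

Now follow the difference backwards through the passage. It satisfies
$$\mathcal L\,\Delta\psi=O(\epsilon)\,(|\Delta\psi|+|\Delta\dot\psi|),\qquad\epsilon(\sigma)=\delta\,\ee^{-6(\Sigma-|\sigma|)/5}.$$
Let $\phi$ be the solution of $\mathcal L\phi=0$ which decays at $+\infty$. Comparison with $\Phi$ shows that $\phi$ has no zero and does not decay at $-\infty$. So $P=\phi^2\cosh\sigma$ is comparable to $\ee^{-\sqrt{13}\,\sigma}$ on all of $\RR$. The complex function $\mu=\Delta\dot\psi/\Delta\psi-\dot\phi/\phi$ is small at $\sigma=\Sigma$, and
$$\frac{d}{d\sigma}(P\mu)=P\,(-\mu^2+O(\epsilon)).$$
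Integrating backwards, $\mu$ remains small and $\int|\mu|\,d\sigma\leq C(|\mu(\Sigma)|+\delta)$. Thus $\arg\Delta\psi$ changes arbitrarily little if $\delta$ is small. As $\ee^{-2\ii\gd(\pm\Sigma)}\to-1$, the difference $x_1^--x_2^-$ is nearly normal to the meridian of $E_j$. This is a contradiction.
\end{proof}

\subsection{The twist of a passage}

\begin{lemma}\label{lem:twist}
Let $\eps=0$, and let $x^-$ and $x^+$ range over small neighbourhoods of points of connections. Suppose that the passage continues as a branch with $\mathsf m=0$ in forward time, and as the $\Rev$-image of one in backward time. There are constants $A,A'>0$ such that, for small $\kappa>0$, the twist of the whole orbit satisfies
$$1+A\kappa\leq\tw\leq1+A'\kappa.$$
\end{lemma}

\begin{proof}
Measure $\theta$ from the section that has zero angular momentum along the meridians issuing from the pole. Then $2\pi\tw$ is the total change in $\theta$. By symmetry it suffices to treat the half $\sigma\geq0$.

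We have $\mathsf a=-\sin2n\,d\ell$, up to the differential of a function vanishing on $n=0$. Also $|s|=O(\kappa^{6/5})$ at $\sigma=0$, and $2(\gd\sigma)'=\omega(1+|s'|^2/V^2)$. So this half contributes
\begin{equation}\label{eq:half}
\pi+\int\Bigl(\sin2n\;\ell'-\frac{\omega|s'|^2}{V^2}\Bigr)d\tau+o(\kappa).
\end{equation}

The normal component of \eqref{eq:mcgehee} can be written as $-n''-\frac12vn'+\tilde Qn=2\omega\cos2n\,\ell'$, where $\tilde Q\to Q$ uniformly as $\kappa\to0$. By Lemma~\ref{lem:lagrange}, $|s'|\leq C\ee^{6t/5}$ for $t\le0$, while $\omega\leq C\kappa\ee^{-t}$. So the right hand side is $O(\kappa)$, and the maximum principle gives $n=O(\kappa)$.

Take any sequence with $\kappa\to0$. Along a subsequence $n/\kappa$ and $\omega/\kappa$ converge to functions on the connection, which we again call $n$ and $\omega$. Then $n$ is the bounded solution of
$$Hn:=-n''-\tfrac12vn'+Qn=2\omega u.$$
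By dominated convergence, the integral in \eqref{eq:half} divided by $\kappa$ tends to $\int(2nu-\omega u^2/v^2)\,d\tau$. It remains to show that this is positive.

The operator $H$ is symmetric and positive for the measure $d\tau/\omega$. Since $H\omega\geq Q\omega$, we have $n=O(\omega)$, and no boundary terms arise below. Hence, for any constant $\gamma$,
$$\int2nu\,d\tau=\langle n,Hn\rangle\geq4\gamma\int\omega u^2\,d\tau-\gamma^2\langle\omega u,H(\omega u)\rangle.$$
On the connection $v'=\frac12u^2$ and $u''+\frac12vu'+\frac14u^3=U_{\ell\ell}u$. One integration by parts gives
$$\langle\omega u,H(\omega u)\rangle=\int\omega u^2B\,d\tau,\qquad B=U_{nn}-U_{\ell\ell}-4u^2+\tfrac12U.$$
Lemma~\ref{lem:connection} says that $4v^2-B\geq1$. With $\gamma=\frac1{13}$ we get
$$4\gamma-\gamma^2B-\frac1{v^2}=\frac1{169}\Bigl(4v^2-B-\frac{(13-2v^2)^2}{v^2}\Bigr)>0,$$
because $6<v^2<5\sqrt2$.
\end{proof}

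\section{Gluing}\label{sec:gluing}

\subsection{Links}

Fix an arc with body $j$ in the middle, and a pole. The hypersurface $v=0$ is transverse to the regularized flow at the midpoint. On it choose coordinates $(\mathbf u,\mathbf w,c)\in\RR^2\times\RR^2\times\RR$ in which the collinear problem is $\mathbf w=c=0$, and $\Rev$ changes the signs of $u_2$ and $w_2$. Normal fields along the arc are identified with vectors $\mathbf w$, and the symmetric field spans the $w_1$-axis.

If $\hat r_0$ is small, the arc corresponds to a value $\alpha_0$. Continue the branches with $\alpha$ near $\alpha_0$ as far as this hypersurface. By Lemma~\ref{lem:euler}, and since $c=O(\eps)$,
$$\mathbf u\to\Gamma(\alpha),\qquad\mathbf w/\sqrt\eps\to S(\alpha)z\qquad(\eps\to0).$$
Here $\Gamma$ is an analytic curve crossing the $u_1$-axis at $\alpha_0$, and $S(\alpha)$ is a real linear isomorphism. From now on $\mathbf w$ stands for $\mathbf w/\sqrt\eps$.

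\begin{definition}
A \defn{link} consists of an arc, an initial pole, and a \defn{level} $\rho$ for which $S(\alpha_0)z_0\ee^{\lambda\rho}$ lies on the $w_1$-axis.
\end{definition}

The possible levels form an arithmetic progression tending to $-\infty$, with step $\pi/\beta$. Consecutive levels give opposite signs of the symmetric field.

We seek an orbit made of a branch from the initial pole, followed by the $\Rev$-image of a second branch from that pole. It ends near the opposite pole. Let $B$ be a small box around $(x(\rho),\alpha_0)$, and mark the second branch with a tilde. The condition is that
$$\Psi:B\times B\to\RR^6,\qquad\Psi=(\mathsf m,\ \tilde{\mathsf m},\ \mathbf u-\Rev\tilde{\mathbf u},\ \mathbf w-\Rev\tilde{\mathbf w})$$
should vanish. This map depends continuously on $\eps,\kappa\ge0$ and on the two \defn{inputs} $x^-,\tilde x^-$.

\begin{lemma}\label{lem:degree}
If $B$ is small, then for all small $\eps,\kappa$ and all inputs, $\Psi$ has no zero on the boundary of $B\times B$ and has degree $\pm1$.
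\end{lemma}

\begin{proof}
It suffices to take $\eps=\kappa=0$, where the inputs play no part. The first two equations say, non-degenerately, that $n=\tilde n=0$. The other two ask for an intersection of a plane analytic curve with its mirror image. The curves are $\Gamma$ and the spiral $\rho\mapsto S(\alpha_0)z_0\ee^{\lambda\rho}$.

Each curve crosses the mirror. Neither coincides locally with its image: for $\Gamma$ this is Lemma~\ref{lem:isolated}, and the image of the spiral winds the opposite way. So each curve crosses its image at an isolated point. Indeed, if the curve is a graph over the mirror then the function changes sign. If it is the graph of $f$ over the other axis, then $f(x)-f(-x)$ changes sign. The degree is the product of these local degrees.
\end{proof}

Suppose that the limiting field $\mathbf w$ is non-zero at every collision of the arc. Then for small $\eps>0$ the orbit is free of collisions. Its word is odd, and is determined by the signs of the field at the collisions, since the only other syzygies are of type $j$.

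For a binary arc with $K\geq1$ collisions of type $i$, Proposition~\ref{prop:binary} shows that the word is $(ij)^{K-1}i$ or $(ji)^Kj$, alternating with the level. For $K=0$ it is $j$. Thus:

\begin{lemma}\label{lem:words}
For $i\ne j$, every odd element of $\langle i,j\rangle$ is the word of a binary link with middle body $j$. The initial pole is arbitrary, and the level may be taken in any sufficiently negative interval of length $2\pi/\beta$.
\end{lemma}

For the exchange arc we take the initial pole $L_-$. We choose the level so that the orbit is in the hemisphere of $L_+$ just before the first collision of type 1. This is the \defn{exchange link}. Fix two disjoint compact intervals $Z_1,Z_2$ as in Lemma~\ref{lem:words}. They define two segments of the meridian of $E_3$, with neighbourhoods $N_1,N_2$ as in Lemma~\ref{lem:past}.

Suppose that one input lies in $N_1$ and the other in $N_2$, and that $\eps=0$ and $\kappa>0$ is small. At a zero of $\Psi$ we have $\alpha=\tilde\alpha=\alpha_0$, so $w_2=0$ would imply $z=\tilde z$. This is excluded by Lemma~\ref{lem:past}. The degree therefore splits into contributions from $w_2>0$ and $w_2<0$, and these are constant for a given order of $N_1$ and $N_2$. For each of the two orders we select a half with non-zero degree.

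At any given collision, the fields which vanish form a line. So if $B$ is small, no field in the selected half vanishes at a collision. By Proposition~\ref{prop:exchange} and the choice of level, the exchange link with first input in $N_i$ has a definite word
\begin{equation}\label{eq:xword}
\mathsf x_i=\mathsf u_i\,\mathsf{131}\,\mathsf v_i,\qquad\mathsf u_i,\mathsf v_i\text{ odd elements of }\langle\mathsf2,\mathsf3\rangle\qquad(i=1,2).
\end{equation}

\subsection{Chains}

A \defn{chain} is a finite sequence of binary and exchange links with alternating initial poles. We require each exchange link to lie between two binary links with middle body 3, one with level in $Z_1$ and the other with level in $Z_2$. The word of the chain is the product of the words of its links. Its \defn{formal twist} is
\begin{equation}\label{eq:formal}
T=\sum_{\text{links}}\bigl(1\pm\mathrm t_j(\mathsf w)\bigr),
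\end{equation}
where $L_\pm$, $j$ and $\mathsf w$ are the initial pole, middle body and word of the link.

An orbit \defn{follows} the chain if $\Psi=0$ for every link, with consecutive links sharing a passage. Thus each input is the mirror image in the equator of the variable $x^+$ or $\tilde x^+$ of the neighbouring link. We regard the orbit as running from $\sigma=0$ in the first passage to $\sigma=0$ in the last. The two outermost inputs are fixed by one of the following \defn{closing conditions}.
\begin{itemize}
\item[(P)] The last passage is the image of the first under a given permutation $\pi$, whose parity is that of the number of links.
\item[(R)] Each of the two end passages is invariant under $\Rev$ composed with a given transposition. By the uniqueness in Lemma~\ref{lem:lagrange}, this just means that its end points are mirror images in the corresponding meridian.
\end{itemize}

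\begin{proposition}\label{prop:glue}
Fix a finite set of links. For every sufficiently small $\mu>0$ there is an $\eps>0$ with the following property. Take any chain of $N$ of these links, with formal twist $T$, and any closing condition. Then every number in $[T+\mu N,\,T+2\mu N]$ is the twist of a solution which follows the chain, satisfies the closing condition, and has the word of the chain.
\end{proposition}

\begin{proof}
Choose the boxes small enough that the inputs of exchange links lie in $N_1$ and $N_2$ as required. Let $A\le A'$ be constants in Lemma~\ref{lem:twist} valid for all pairs of our links, and put $\kappa_0=\mu/2A'$ and $\kappa_1=3\mu/A$.

Consider the equations of all $N$ links together on the product of their domains, restricted to the selected half at each exchange link. For $\eps=0$ and $\kappa\in[\kappa_0,\kappa_1]$, no link has a zero on the boundary of its domain, whatever its admissible inputs. By compactness the same is true for small $\eps>0$, and every zero then gives a collision-free orbit with the expected word. These conditions involve one link at a time, so $\eps$ does not depend on the chain.

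Move all the inputs linearly to fixed admissible values. This homotopy has no zeros on the boundary, and it decouples the system. So the degree is a product of non-zero degrees. By the Leray--Schauder continuation theorem \cite{Mawhin}, there is a connected set of zeros joining $\kappa=\kappa_0$ to $\kappa=\kappa_1$.

Near an Euler rest point the sides of the triangle turn at a rate $O(|\zeta|+\hat\omega)=O(\ee^{-t/2})$. So as $\eps\to0$, each passage together with its two Euler parts contributes the twist considered in Lemma~\ref{lem:twist}. Each arc contributes $\pm\mathrm t_j(\mathsf w)$, as explained after \eqref{eq:tj}. Under (R), each end passage contributes half of its twist. All this convergence is uniform. For small $\eps$, the total twist is therefore less than $T+\mu N$ at $\kappa=\kappa_0$, and greater than $T+2\mu N$ at $\kappa=\kappa_1$. On the connected set it takes every value in between.
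\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Turning backwards}

\begin{proposition}\label{prop:negative}
There is a chain $\mathcal N$ of $40$ links, starting at $L_+$, with trivial word and formal twist $-2$.
\end{proposition}

\begin{proof}
With the notation of \eqref{eq:xword}, Lemma~\ref{lem:words} provides binary links $C_1,C_2$ from $L_+$, with middle body 3, with levels in $Z_1,Z_2$ respectively, and with words
$$\mathsf c_1=\mathsf v_2^{-1}\,\mathsf3\,\mathsf u_1^{-1},\qquad\mathsf c_2=\mathsf v_1^{-1}\,\mathsf3\,\mathsf u_2^{-1}.$$
Follow each of them by the exchange link. Writing $\mathsf v=\mathsf v_2$, this block of four links has word
$$\mathsf c_1\mathsf x_1\mathsf c_2\mathsf x_2=\mathsf v^{-1}(\mathsf{31})^4\,\mathsf v.$$
As $\mathsf v$ is odd and $\mathrm t_2(\mathsf{31})=\frac23$, the value of $\mathrm t_2$ on this word is $-\frac83$. However, the links $C_i$ must be counted with $\mathrm t_3$. By \eqref{eq:tj}, $\mathrm t_3-\mathrm t_2=-\frac13$ on odd elements of $\langle\mathsf2,\mathsf3\rangle$. So the block contributes $4-\frac83-\frac23=\frac23$ to \eqref{eq:formal}.

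Take nine such blocks. Follow them by four binary links with middle body 3 and with words
$$\mathsf v^{-1},\qquad(\mathsf{13})^{35}\mathsf1,\qquad\mathsf3,\qquad\mathsf v,$$
the first having its level in $Z_1$. The total word is trivial. Since $\mathrm t_3(\mathsf{13})=\frac13$, the last four links contribute $4-12$. The formal twist is therefore $9\cdot\frac23-8=-2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For each letter $j$ and each pole, fix a link with $K=0$ and word $j$. Let $\mathcal P$ be a chain of two of these links with the same letter, starting at $L_+$. It has trivial word and formal twist 2. Let $\mathcal M$ be a similar chain whose two levels differ from each other and from every other level in use. We call $\mathcal M$ the \defn{marker}. Apply Proposition~\ref{prop:glue}, with $\mu<\frac1{20}$, to these links and those of $\mathcal N$.

Given $g=(R_\theta,\pi)$ and a component of $\Lambda^gX$, let $\mathsf w$ and $T_*$ be as in Lemma~\ref{lem:components}. Let $\mathcal A$ be the chain that spells $\mathsf w$ letter by letter from $L_+$. The chain
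\begin{equation}\label{eq:chain}
\mathcal M\,\mathcal P^{M}\,\mathcal N^{M+M'}\,\mathcal A
\end{equation}
has word $\mathsf w$. It has $N=N_0+42M+40M'$ links and formal twist $T=T_0-2M'$, where $N_0$ and $T_0$ depend only on $\mathsf w$.

Let $M'$ be large. Then $\mu N\leq T_*-T$ when $M=0$, and for the greatest $M$ with this property we also have $T_*-T\leq2\mu N$. Proposition~\ref{prop:glue} with condition (P) gives a solution with twist $T_*$. It repeats itself up to $\pi$ and a rotation. After rescaling, it lies in the given component by Lemma~\ref{lem:components}. The number $N$ of close approaches to triple collision tends to infinity with $M'$, so we obtain infinitely many inequivalent solutions. \qed

\subsection{Proof of Theorem~\ref{thm:choreo}}

Since $k$ is prime to 3, the group $C(3,k/\ell)$ is cyclic. It is generated by a time shift of $1/3k$ combined with an element $g\in\SO(2)\times S_3$. Restriction to $[0,1/3k]$ identifies its fixed loops with $\Lambda^gX$ \cite{MS}. So existence in this case is Theorem~\ref{thm:main}.

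The group $D(3,k/\ell)$ is dihedral. Restriction to $[0,1/6k]$ identifies its fixed loops with the paths from $Y_0$ to $Y_1$, where each $Y_i$ is the set of isosceles configurations with a given apex and a given axis. Each component of $Y_i$ is a half-plane which contains triangles of both equilateral shapes, and paths in it have twist zero. So every component of the space of these paths contains a path that starts over $L_+$ and ends over a pole. Let $\mathsf w$ and $T_*$ be its word and twist.

Apply Proposition~\ref{prop:glue} to the chain \eqref{eq:chain}, with condition (R) for the two transpositions concerned. Rotate the resulting solution so that it starts in the correct component of $Y_0$. Sliding its ends to the poles through isosceles triangles gives a path with word $\mathsf w$ and twist $T_*$. Hence the solution ends on $Y_1$ and lies in the given component. By (R), it is invariant under the reversing symmetries at both ends. After rescaling, it is therefore a choreography fixed by $D(3,k/\ell)$.

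It remains to see, in both cases, that there is no further symmetry. Any symmetry permutes the passages and preserves the distances $|x^\pm|$ from the poles. If the boxes are small, it therefore permutes the copies of the marker, of which there are $|G|$ in one period. Suppose that it fixes one copy. As the two levels of the marker differ, it then acts trivially on the time circle, and so it fixes every configuration of the orbit. Near an exchange link the orbit contains scalene triangles which are not collinear, and these are fixed only by the identity of $\OO(2)\times S_3$. So the symmetry group has order at most $|G|$, and it equals $G$. \qed

\begin{remark}\label{rmk:masses}
A single finite set of links, and single values of $\mu$ and $\eps$, serve for every component. The argument then involves only finitely many continuous maps on compact sets. They are built from non-degenerate boundary value problems on bounded time intervals and from $\Rev$, which is a symmetry for all masses. These maps, and the strict inequalities used in Proposition~\ref{prop:glue}, persist when the masses are perturbed. So there is a neighbourhood of equal masses in which Theorem~\ref{thm:main} holds for all $g\in\SO(2)$ simultaneously.
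\end{remark}

\small
\begin{thebibliography}{99}
\bibitem{ACS} A.~Albouy, H.~E.~Cabral and A.~A.~Santos, Some problems on the classical $n$-body problem. \emph{Celestial Mech. Dynam. Astronom.} 113 (2012), 369--375.
\bibitem{Chen} K.-C.~Chen, Existence and minimizing properties of retrograde orbits to the three-body problem with various choices of masses. \emph{Ann. of Math.} 167 (2008), 325--348.
\bibitem{CM} A.~Chenciner and R.~Montgomery, A remarkable periodic solution of the three-body problem in the case of equal masses. \emph{Ann. of Math.} 152 (2000), 881--901.
\bibitem{Deng} B.~Deng, The \v Sil'nikov problem, exponential expansion, strong $\lambda$-lemma, $C^1$-linearization, and homoclinic bifurcation. \emph{J. Differential Equations} 79 (1989), 189--231.
\bibitem{Kaplan} S.~R.~Kaplan, Symbolic dynamics of the collinear three-body problem. arXiv:math/9902083 (1999).
\bibitem{Mawhin} J.~Mawhin, Leray--Schauder degree: a half century of extensions and applications. \emph{Topol. Methods Nonlinear Anal.} 14 (1999), 195--228.
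\bibitem{McGehee} R.~McGehee, Triple collision in the collinear three-body problem. \emph{Invent. Math.} 27 (1974), 191--227.
\bibitem{Moe81} R.~Moeckel, Orbits of the three-body problem which pass infinitely close to triple collision. \emph{Amer. J. Math.} 103 (1981), 1323--1341.
\bibitem{Moe89} R.~Moeckel, Chaotic dynamics near triple collision. \emph{Arch. Rational Mech. Anal.} 107 (1989), 37--69.
\bibitem{MM} R.~Moeckel and R.~Montgomery, Realizing all reduced syzygy sequences in the planar three-body problem. \emph{Nonlinearity} 28 (2015), 1919--1935; see also arXiv:1412.2263.
\bibitem{MS} J.~Montaldi and K.~Steckles, Classification of symmetry groups for planar $n$-body choreographies. \emph{Forum Math. Sigma} 1 (2013), e5.
\bibitem{MontBraids} R.~Montgomery, The $N$-body problem, the braid group, and action-minimizing periodic solutions. \emph{Nonlinearity} 11 (1998), 363--376.
\bibitem{MontBook} R.~Montgomery, \emph{Four Open Questions for the $N$-Body Problem}. Cambridge University Press, 2024.
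\bibitem{Moore} C.~Moore, Braids in classical dynamics. \emph{Phys. Rev. Lett.} 70 (1993), 3675--3679.
\bibitem{Poincare} H.~Poincar\'e, Sur les solutions p\'eriodiques et le principe de moindre action. \emph{C. R. Acad. Sci. Paris} 123 (1896), 915--918.
\bibitem{Shilnikov} L.~P.~Shilnikov, On a Poincar\'e--Birkhoff problem. \emph{Math. USSR-Sb.} 3 (1967), 353--371.
\bibitem{Simo} C.~Sim\'o, Dynamical properties of the figure eight solution of the three-body problem. \emph{Contemp. Math.} 292 (2002), 209--228.
\bibitem{Yu} G.~Yu, Simple choreographies of the planar Newtonian $N$-body problem. \emph{Arch. Rational Mech. Anal.} 225 (2017), 901--935.
\end{thebibliography}

\end{document}
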